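\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pr}{pr}

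\title[Residual Finiteness and Combinatorics]{Residual Finiteness of Line Arrangement Groups is not Combinatorial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct two line arrangements with rational equations and the same combinatorial type such that the fundamental group of one complement is residually a finite $2$-group, while that of the other is not residually finite. This strengthens Rybnikov's theorem: neither residual finiteness nor residual nilpotence of an arrangement group is determined by the combinatorics. The proof reduces these properties to the separability of an orbit in a product of free groups, and it needs no computer.
\end{abstract}

\maketitle

By a theorem of Rybnikov~\cite{ry}, the combinatorics of a line arrangement $\cA$ in the complex projective plane does not determine the group $G(\cA):=\pi_1(\PP^2\setminus\bigcup\cA)$. A detailed proof, based on the truncated Alexander Invariant, was given by Artal, Carmona, Cogolludo and Marco~\cite{accm}. Since then, lattice-isomorphic arrangements with different groups have been found which are Galois conjugate~\cite{acgm}, which have only eleven lines~\cite{gb}, or which have rational equations and different torsion in their lower central series quotients~\cite{agv}. Recently Suciu~\cite{su} has shown that the profinite completion of $G(\cA)$ is not combinatorial either, already for Rybnikov's pair.

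In all these works the groups are told apart by nilpotent quotients of small class. Such a comparison leaves open whether the two groups are of a different nature. For instance, it says nothing about the elements that die in every finite quotient. There are combinatorial conditions that exclude such elements, such as being supersolvable~\cite{fr} or graphic~\cite{graphic}; see also~\cite{cfr}. One may thus ask whether residual finiteness, or residual nilpotence, is a property of the intersection lattice. We prove that it is not.

\begin{mainthm}
There are two arrangements $\cA^+$ and $\cA^-$ of $166$ lines, defined over $\QQ$ and having the same combinatorial type, such that $G(\cA^+)$ is residually a finite $2$-group and $G(\cA^-)$ is not residually finite.
\end{mainthm}

The statement on $\cA^-$ alone is related to Zariski's question on residual finiteness of plane curve groups (see~\cite{yz}), and it shows that the assertion on complexified real arrangements in the preprint~\cite{real} cannot hold in general. Our concern here is the contrast between $\cA^-$ and $\cA^+$. It requires control of the whole group $G(\cA^+)$, and not just of some of its quotients. The argument has three steps.

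\begin{enumerate}[(S1)]
\item Both arrangements are supersolvable up to one missing line, which would pass through a double point. To such an arrangement we attach a subset $\Omega$ of a free group, the \emph{twisting set}. If the braid monodromy is large enough, the residual properties of $G(\cA)$ are governed by the closure of $\Omega$.
\item For $\cA^\pm$ we show that the braid monodromy is large enough, and that $\Omega$ is described by six equations in free groups of rank two.
\item These equations depend on a sign which, as in Rybnikov's construction, the combinatorics does not record. For one sign, a pro-$2$ solution always produces a discrete one. For the other sign, the equations contain a fixed point problem which has approximate solutions in all finite quotients but, by the Schwarz Lemma, no exact solution.
\end{enumerate}

Step (S1) rests on braid monodromy as in~\cite{cs}, and Step (S2) on a lemma of Nori~\cite{no}. Step (S3) borrows two ideas from the theory of self-similar groups: virtual endomorphisms induced by rational maps, together with their contraction~\cite{ne}, and a commutator argument of the kind used for normal subgroups of branch groups~\cite{gr}.

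The arrangements are built in Section~\ref{sec-set}, where their combinatorics are compared. Sections~\ref{sec-tw} and~\ref{sec-comp} contain Steps (S1) and (S2). Section~\ref{sec-res} contains Step (S3) and ends with the proof of the Main Theorem.

\section{Settings and Construction}\label{sec-set}

Two arrangements have the same \emph{combinatorial type} if there is a bijection between their lines that preserves concurrency in both directions. A group is \emph{residually $2$} if each non-trivial element survives in a finite $2$-group quotient. We write $[g,h]:=ghg^{-1}h^{-1}$. We will use both the profinite and the pro-$2$ topologies on groups. For each of them, homomorphisms are continuous, epimorphisms are open, and a finite direct product carries the product topology.

\begin{notation}\label{not-coord}
Fix affine coordinates $(x,v)$ on $\PP^2$. The \emph{verticals} are the lines $x=\text{const}$ and the line at infinity; their common point is denoted by $X$. They are parametrized by $t:=1/x\in\PP^1$. For $p\neq q$ in $\CC$, put
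\[
a:=\{v=0\},\qquad b:=\{v=x\},\qquad \ell(p,q):=\{(q-p)v=1-px\}.
\]
The line $\ell(p,q)$ meets $a$ over $t=p$ and $b$ over $t=q$, while $a$ and $b$ meet over $t=\infty$. On the vertical over $t\neq\infty$ we use the coordinate $z:=1-x/v$. In it, the traces of our lines and the point $X$ are
\begin{equation}\label{eq-z}
z_a=\infty,\qquad z_b=0,\qquad z_X=1,\qquad z_{\ell(p,q)}=\frac{t-q}{t-p}.
\end{equation}
\end{notation}

The construction starts with the system
\begin{equation}\label{eq-eta}
1-\eta_1^2=\eta_2,\qquad \eta_2^2=\eta_3^2,\qquad \eta_3=\frac{1-\eta_1}{2},
\end{equation}
and its two solutions
\[
\eta^+:=\Bigl(-\frac32,-\frac54,\frac54\Bigr),\qquad
\eta^-:=\Bigl(-\frac12,\frac34,\frac34\Bigr).
\]
Let $\eta$ be either of them. Indices $j$ are taken modulo $3$. Given parameters $\tau_j\in\CC$ and $\kappa_j\in\CC^*$, consider the coordinate
\[
y_j:=\eta_j+\frac{\kappa_j}{t-\tau_j}
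\]
on the $t$-line. The values of $t$ at which $y_j$ equals $0,\infty,1,-1,1/\eta_j$ are denoted by
\[
0_j,\quad \infty_j,\quad 1_j,\quad \bar1_j,\quad *_j .
\]
They form the \emph{block} $V_j$. Each of them has the form $\tau_j+c\kappa_j$, with five distinct constants $c\in\QQ$.

\begin{example}[The triangles]
For $j=1,2$ let
\[
\Delta_j:=\{\ell(0_j,\bar1_j),\ \ell(\infty_j,\bar1_j),\ \ell(1_j,*_j)\}.
\]
In the third triangle the roles of $a$ and $b$ are exchanged:
\[
\Delta_3:=\{\ell(\bar1_3,0_3),\ \ell(\bar1_3,\infty_3),\ \ell(*_3,1_3)\}.
\]
\end{example}

\begin{example}[The pencils]
Consider the following pairs of coordinates on the $t$-line:
\begin{gather*}
(f_1,g_1):=(1-\eta_1y_1,\ y_2),\qquad (f_2,g_2):=(\eta_2y_2,\ \eta_3y_3),\\
(f_3,g_3):=\Bigl(y_3,\ \frac{1-y_1}{2}\Bigr).
\end{gather*}
By~\eqref{eq-eta}, $f_j$ and $g_j$ agree at $t=\infty$. Let $\Lambda_j$ consist of the three lines $\ell(f_j^{-1}(\xi),g_j^{-1}(\xi))$, $\xi=0,1,\infty$, that is,
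\begin{align*}
\Lambda_1&=\{\ell(*_1,0_2),\ \ell(0_1,1_2),\ \ell(\infty_1,\infty_2)\},\\
\Lambda_2&=\{\ell(0_2,0_3),\ \ell(*_2,*_3),\ \ell(\infty_2,\infty_3)\},\\
\Lambda_3&=\{\ell(0_3,1_1),\ \ell(1_3,\bar1_1),\ \ell(\infty_3,\infty_1)\}.
\end{align*}
\end{example}

The six sets $\Delta_j,\Lambda_j$ will be called \emph{pieces}. Their union, which has $18$ lines, is denoted by $R$.

\begin{lemma}\label{lem-normal}
Let the parameters be generic.
\begin{enumerate}[\rm(1)]
\item A general vertical has a projective coordinate in which the lines of $\Lambda_j$ are at $0,1,\infty$, the lines $a,b$ are at $f_j,g_j$, and $X$ is at a point independent of $t$. The lines of $\Lambda_j$ are concurrent, over the only $t\neq\infty$ where $f_j=g_j$.
\item A general vertical has a projective coordinate in which the lines of $\Delta_j$ are at $0,\infty,1/y_j$ and $X$ is at $-1$, while $a,b$ are at $y_j,\eta_j$ if $j=1,2$ and at $\eta_3,y_3$ if $j=3$. The vertices of $\Delta_j$ lie over $\bar1_j,0_j,\infty_j$. Their $z$-coordinates are $0$, $\frac1{1+\eta_j}$, $\frac{\eta_j}{1+\eta_j}$ if $j=1,2$, and the inverses of these expressions if $j=3$.
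\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $A:=g_j^{-1}\circ f_j$ is affine, and its slope is a non-zero constant times $\kappa_{j+1}/\kappa_j$. Hence it has one fixed point $m\in\CC$. All the lines $\ell(p,Ap)$ pass through one point over $t=m$. For $t\neq m$, the map $p\mapsto (t-Ap)/(t-p)$ parametrizes the vertical over $t$, and sends $t,A^{-1}t,m$ to $z_a,z_b,z_X$. Take $f_j(p)$ as the coordinate.

(2) Let $j=1,2$ and drop the index. By~\eqref{eq-z} the three lines are at
\[
z'=\frac{\eta(1+y)}{(1+\eta)y},\qquad z''=\frac{1+y}{1+\eta},\qquad z'''=\frac{1-\eta y}{(1+\eta)(1-y)} .
\]
This gives the vertices, and $y(z-z')/(z-z'')$ is the required coordinate. For $j=3$ replace $z$ by $1/z$.
\end{proof}

We must rule out accidental coincidences. Regard the fifteen elements of the blocks as linear forms on the space $E:=\CC^6$ of all $(\tau_j,\kappa_j)_j$. Two forms in the same block are independent, and different blocks involve different variables. The \emph{collision polynomials} are $p$, $q$, $p-q$ for each $\ell(p,q)\in R$, and $pq'-p'q$ for each pair of distinct lines $\ell(p,q),\ell(p',q')\in R$. They express that two of the points~\eqref{eq-z} coincide for $t=0$. To pass to another value of $t$, one replaces each $\tau_j$ by $\tau_j-t$.

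For $r=\ell(p,q)$ and $r'=\ell(p',q')$ in different pieces, put
\[
Q_{rr'}:=\begin{cases} q-q'&\text{if }p=p',\\ p-p'&\text{if }q=q',\\ pq'-p'q&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem-coll}
The polynomial $Q_{rr'}$ is irreducible, and it divides no collision polynomial other than that of the pair $\{r,r'\}$.
\end{lemma}

\begin{proof}
The linear case occurs for eight pairs, which give, up to sign,
\begin{gather*}
\bar1_1-1_2,\quad \bar1_1-\infty_2,\quad 0_1-1_3,\quad \infty_1-1_3,\\
\bar1_2-0_3,\quad \bar1_2-\infty_3,\quad 0_2-\bar1_3,\quad \infty_2-\bar1_3 .
\end{gather*}
These are pairwise non-proportional, and none is proportional to the form $p-q$ of a line of $R$.

In the other cases $Q_{rr'}$ is a quadratic form of rank at least $3$, hence irreducible. This is clear for two triangles, for two pencils, and for $\Delta_{j+2}$ and $\Lambda_j$. If $r\in\Delta_j$ and $r'\in\Lambda_j$, then $p'=cp+c'q$ with $c'\neq0$, and $Q_{rr'}=p(q'-cq)-c'q^2$. The case of $\Delta_{j+1}$ and $\Lambda_j$ is symmetric. Two lines of one triangle give a polynomial in a single block, whereas $Q_{rr'}$ involves at least two blocks. Two lines of $\Lambda_j$ give a form $Q_j$ of rank $4$, which defines the hypersurface $f_j=g_j$. It remains to see that no quadratic $Q_{rr'}$ is proportional to another one, or to some $Q_j$.

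Grade polynomials by their degrees in the three blocks. Suppose that $r$ or $r'$ belongs to a pencil. Then $pq'$ and $p'q$ have different multidegrees. They involve the blocks $\{j,j+2\}$ and $\{j+1,j+1\}$ for the pieces $\Lambda_j,\Lambda_{j+1}$, and the blocks $\{k,j+1\}$ and $\{k,j\}$ for the pieces $\Delta_k,\Lambda_j$. So $Q_{rr'}$ determines the two pieces, and the linear factors of its two homogeneous parts determine $r$ and $r'$.

The remaining forms are multihomogeneous. Let $r\in\Delta_j$ and $r'\in\Delta_{j+1}$. The equation $Q_{rr'}=0$ reads $z_r(y_j)=z_{r'}(y_{j+1})$, and both sides are M\"obius functions. If another pair $s\in\Delta_j$, $s'\in\Delta_{j+1}$ gave the same hypersurface, then $s\neq r$, $s'\neq r'$ and $z_s\circ z_r^{-1}=z_{s'}\circ z_{r'}^{-1}$. The fixed points of $z_s\circ z_r^{-1}$ are $1$ and the $z$-coordinate of $r\cap s$. By Lemma~\ref{lem-normal} these coordinates are
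\[
\begin{array}{c|ccc}
&\Delta_1&\Delta_2&\Delta_3\\ \hline
\eta^+&0,\ -2,\ 3&0,\ -4,\ 5&\infty,\ 9/4,\ 9/5\\
\eta^-&0,\ 2,\ -1&0,\ 4/7,\ 3/7&\infty,\ 7/4,\ 7/3
\end{array}
\]
Only $0$ is repeated in a row. The multipliers at $0$ are $(-\eta_1)^{\pm1}$ and $(-\eta_2)^{\pm1}$, which are different.

Finally, if $Q_{rr'}$ were proportional to $Q_j$, we would have $(f_j(p),f_j(q))=(g_j(p'),g_j(q'))$. The possible values of the two sides are
\[
\begin{array}{c|l|l}
j&(f_j(p),f_j(q))&(g_j(p'),g_j(q'))\\ \hline
1&(1,1+\eta_1),\,(\infty,1+\eta_1),\,(1-\eta_1,0)&(0,-1),\,(\infty,-1),\,(1,1/\eta_2)\\
2&(0,-\eta_2),\,(\infty,-\eta_2),\,(\eta_2,1)&(-\eta_3,0),\,(-\eta_3,\infty),\,(1,\eta_3)\\
3&(-1,0),\,(-1,\infty),\,(1/\eta_3,1)&(\frac12,1),\,(\infty,1),\,(0,\frac{\eta_1-1}{2\eta_1})
\end{array}
\]
and there is no match for $\eta=\eta^\pm$.
\end{proof}

\begin{definition}
Choose generic rational parameters, and let $S:=R\cup\{a,b\}$, where $R$ is built from $\eta^\pm$. The arrangement $\cA^\pm$ consists of $S$, the line at infinity, and the verticals through all the intersection points of $S$ \emph{except} $a\cap b$.
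\end{definition}

\begin{proposition}\label{prop-comb}
The arrangements $\cA^+$ and $\cA^-$ are defined over $\QQ$, have $166$ lines, and have the same combinatorial type. In both, $a\cap b$ is the only intersection point of $S$ on $x=0$, and no line of $R$ contains it.
\end{proposition}

\begin{proof}
The line $\ell(p,q)$ meets $x=0$ at $v=1/(q-p)$. The $18$ forms $q-p$ are non-zero and distinct: within a triangle this follows from the position of the vertices, and otherwise from the coefficients of the $\tau_j$ and $\kappa_j$. This proves the last assertion.

There are $135$ pairs of lines of $R$ in different pieces, and $127$ of them have quadratic $Q_{rr'}$. By Lemma~\ref{lem-coll}, each of these gives a double point of $S$ whose vertical contains no other intersection point of $S$. The forms $Q_j$ are irreducible and distinct, so the three triple points of the pencils are also alone on their verticals. The remaining points lie over the fifteen elements $c$ of the blocks. Over $c$, the line $a$ meets the lines with $p=c$, and $b$ meets those with $q=c$. If $c=0_j$ or $c=\infty_j$, there is moreover one vertex of $\Delta_j$ outside $a\cup b$. By genericity, no intersection point of $S$ lies at infinity.

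This description is the same for $\eta^+$ and $\eta^-$. The number of lines is $20+1+(127+3+15)=166$.
\end{proof}

\section{The Twisting Set}\label{sec-tw}

In this section $S=R\sqcup\{a,b\}$ is any finite set of non-vertical lines whose only intersection point on $x=0$ is the double point $a\cap b$. As before, $\cA$ is obtained by adding the line at infinity and the verticals through the other intersection points.

Let $\FF$ be the fundamental group of the complement in the $x$-line $\CC$ of the abscissas of all intersection points, with base point near $0$. Let $\gamma_0\in\FF$ be a small loop around $0$. The braid monodromy is a homomorphism from $\FF$ to the pure braid group $P$ with strands $S$. We denote its image by $\Mon$. It sends $\gamma_0$ to the full twist $T$ of the two nearby strands $a,b$.

Adding one more strand $s$, we get the pure braid group $\tilde P=\FF_S\rtimes P$, where $\FF_S$ is the free fundamental group of the fibre. By the Zariski--Van Kampen method (see~\cite{cs}),
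\begin{equation}\label{eq-zvk}
G(\cA)=(\FF_S\rtimes\FF)/\langle\!\langle\gamma_0\rangle\!\rangle .
\end{equation}

\begin{notation}
The kernels of the maps that forget the strand $b$ are the free groups
\[
D=\FF_R*\langle T\rangle\subset P,\qquad \tilde D=\FF_R*\langle T\rangle*\langle Z\rangle\subset\tilde P .
\]
Here $\FF_R$ is generated by the standard twists of $b$ with the strands in $R$, and $Z\in\FF_S$ is the twist of $b$ with $s$. Let $J$ and $\tilde J$ be the kernels of the retractions of $D$ and $\tilde D$ onto $\FF_R$. Then $J$ is free on the elements $T_h:=hTh^{-1}$, $h\in\FF_R$, and $\tilde J$ is free on the $T_h$ together with the $hZh^{-1}$.
\end{notation}

For $g\in P$, let $\alpha(g)$ be obtained by forgetting $b$, and $\beta(g)$ by forgetting $a$. Since $a$ and $b$ start close to each other, both are pure braids on the same strands $R\cup\{\bullet\}$. They agree after forgetting $\bullet$. Thus
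\[
\delta(g):=\beta(g)\alpha(g)^{-1}
\]
belongs to the fundamental group of the fibre punctured at $R$, which we identify with $D/J=\FF_R$.

Let $g'$ be the braid obtained from $\alpha(g)$ by doubling the strand $\bullet$. It commutes with $T$, and $d:=g(g')^{-1}$ is an element of $D$ with image $\delta(g)$ in $\FF_R$. Therefore
\begin{equation}\label{eq-conj}
gTg^{-1}=dTd^{-1}\quad\text{is conjugate in $J$ to }T_{\delta(g)} .
\end{equation}
In particular, $D$ acts transitively on the conjugates of $T$, these conjugates generate $J$, and $\delta(g)$ depends only on $gTg^{-1}$. Note also that $\delta(hg)=h\delta(g)$ for $h\in\FF_R$.

\begin{definition}
The \emph{twisting set} of $\cA$ is $\Omega:=\delta(\Mon)\subset\FF_R$. We say that $\cA$ is \emph{saturated} if the set $\{gTg^{-1}\mid g\in\Mon\}$ is stable under conjugation by $J$.
\end{definition}

Let $\cW$ be the normal closure of $T$ in the subgroup $\FF_S\rtimes\Mon$ of $\tilde P$.

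\begin{lemma}\label{lem-W}
\leavevmode
\begin{enumerate}[\rm(1)]
\item The kernel of $\FF_S\to G(\cA)$ is $\cW\cap\FF_S$, and $G(\cA)$ embeds in the direct product of a free group and $(\FF_S\rtimes\Mon)/\cW$.
\item If $\cA$ is saturated, then $\cW$ is the normal closure in $\tilde J$ of $\{T_h\mid h\in\Omega\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $C$ be the normal closure of $T$ in $\Mon$. Both $\cW$ and the normal closure of $\gamma_0$ in~\eqref{eq-zvk} meet $\FF_S$ in $[\FF_S,C]$. Hence the natural map $G(\cA)\to(\FF_S\rtimes\Mon)/\cW$ is injective on the image of $\FF_S$. The quotient of $G(\cA)$ by this image is the free group $\FF/\langle\!\langle\gamma_0\rangle\!\rangle$.

(2) The proof of~\eqref{eq-conj} works in $\tilde P$. It shows that each conjugate of $T$ under $\FF_S\rtimes\Mon$ is conjugate in $\tilde J$ to some $T_h$ with $h\in\Omega$, and that every $h\in\Omega$ occurs. It remains to see that $\tilde J=(\tilde J\cap\FF_S)J$ normalizes $\cW$. The group $\FF_S$ does so by definition. So does $J$, since it normalizes $\FF_S$ and preserves the set of $\Mon$-conjugates of $T$.
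\end{proof}

\begin{theorem}\label{thm-crit}
Let $\cA$ be saturated.
\begin{enumerate}[\rm(1)]
\item If $\Omega$ is closed in the pro-$2$ topology of $\FF_R$, then $G(\cA)$ is residually $2$.
\item If $\Omega$ is not closed in the profinite topology of $\FF_R$, then $G(\cA)$ is not residually finite.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Free groups are residually $2$. By Lemma~\ref{lem-W}(1), it suffices to prove that $\cW$ is closed in the pro-$2$ topology of $\tilde P$.

We first show that it is closed in $\tilde D$. Since $\tilde J$ is closed, we only need to separate $\cW$ from an element $w\in\tilde J\setminus\cW$. Let $I\subset\FF_R$ be the finite set of indices of the basis elements of $\tilde J$ that occur in $w$. Choose an epimorphism $\pi$ from $\FF_R$ onto a finite $2$-group $B$, injective on $I$, such that $\pi(I\setminus\Omega)\cap\pi(\Omega)=\emptyset$. The induced map $\tilde D\to B*\langle T\rangle*\langle Z\rangle$ sends $\tilde J$ onto a normal subgroup $J_B$ of index $|B|$, which is free on the $B$-conjugates of $T$ and $Z$. By Lemma~\ref{lem-W}(2), the image $\cW_B$ of $\cW$ is the normal closure in $J_B$ of the $T_h$, $h\in\pi(\Omega)$. By the choice of $\pi$, it does not contain the image of $w$. As $J_B/\cW_B$ is free, $\cW_B$ is closed in $J_B$. It is then closed in $B*\langle T\rangle*\langle Z\rangle$, because a normal subgroup of $2$-power index is open and inherits its own pro-$2$ topology.

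Now write $\tilde P=\tilde D\rtimes P'$, where $P'$ is a pure braid group acting trivially on the abelianization of $\tilde D$. Each normal subgroup of $2$-power index in $\tilde D$ contains a characteristic one, say $D_1$. The automorphisms of a finite $2$-group that are trivial on its abelianization form a $2$-group. So $\tilde D\to\tilde D/D_1$ extends to a homomorphism from $\tilde P$ to a finite $2$-group containing $\tilde D/D_1$. Thus $\tilde P$ induces on $\tilde D$ its own pro-$2$ topology. By induction, the same argument shows that $P'$ is residually $2$, so $\tilde D$ is closed in $\tilde P$. Hence $\cW$ is closed in $\tilde P$.

(2) Let $g\notin\Omega$ be in the closure of $\Omega$, and put $w:=[T_g,Z]\in\FF_S$. By Lemma~\ref{lem-W}(2), $T_g$ and $Z$ are distinct basis elements of the free group $\tilde J/\cW$. So $w$ is non-trivial in $G(\cA)$.

Take a finite quotient of $G(\cA)$. Some characteristic subgroup $\FF_1$ of finite index in $\FF_S$ maps trivially to it. Conjugation defines a homomorphism from $\FF_R\subset P$ to the finite group $\Aut(\FF_S/\FF_1)$. Choose $h\in\Omega$ with the same image as $g$. Then $w\equiv[T_h,Z]$ modulo $\FF_1$, and $[T_h,Z]\in\cW\cap\FF_S$. Hence $w$ dies in the finite quotient.
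\end{proof}

\section{Twisting Sets and Braid Monodromy of $\cA^\pm$}\label{sec-comp}

Let $\cA$ be either $\cA^+$ or $\cA^-$. We will not compute its braid monodromy. Instead, we enlarge $\Mon$ by letting the parameters move, which does not change the conjugacy class of $T$.

\begin{lemma}\label{lem-family}
Let $Y$ be a smooth connected variety. Suppose that a dense Zariski open set $Y'\subset Y$ is a locally trivial fibration whose fibre $C$ is a punctured sphere, and that one puncture is preserved by the monodromy. Let $\gamma$ be a loop around that puncture. Then each conjugate of $\gamma$ in $\pi_1(Y)$ is a conjugate by an element of the image of $\pi_1(C)$.
\end{lemma}

\begin{proof}
The map $\pi_1(Y')\to\pi_1(Y)$ is onto. The group $\pi_1(Y')$ acts on the image of $\pi_1(C)$ through orientation-preserving homeomorphisms of $C$ that fix the puncture. These preserve the conjugacy class of $\gamma$ in $\pi_1(C)$.
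\end{proof}

We will also use the following case of~\cite[Lemma 1.5]{no}: if $Y\to U$ is a smooth surjective morphism of smooth connected complex varieties with connected fibres, and $C$ is a general fibre, then $\pi_1(C)\to\pi_1(Y)\to\pi_1(U)\to1$ is exact.

\begin{notation}
Let $\Sigma:=\PP^1\setminus\{0,1,\infty\}$. The coordinate $z$ identifies the quotient of $P$ by its centre with $\Pi:=\pi_1(\Conf_R\Sigma)$. The group $D$ embeds in $\Pi$, and $\delta$ is defined on $\Pi$. For a piece $e$, let $\Pi_e:=\pi_1(\Conf_e\Sigma)$, and let $T_e\in\Pi_e$ be the image of $T$. Put $\cN:=\ker(\Pi\to\prod_e\Pi_e)$.

Let $E^\circ\subset E$ be the set where no collision polynomial vanishes. The functions $z_{\ell(p,q)}=q/p$ define a map $E^\circ\to\Conf_R\Sigma$. The image of $\pi_1(E^\circ)$ in $\Pi$ is denoted by $\cM$.
\end{notation}

The lines $t\mapsto(\tau_j-t,\kappa_j)_j$ fibre a dense open subset of $E^\circ$ by punctured spheres. By~\eqref{eq-z}, the fibre through our generic parameters gives the image of $\Mon$ in $\Pi$, and its puncture $t=\infty$ gives $T$. By Lemma~\ref{lem-family}, $T$ has the same conjugates under $\Mon$ and under $\cM$. Therefore
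\begin{equation}\label{eq-M}
\Omega=\delta(\cM),\qquad\text{and $\cA$ is saturated if }J\subset\cM .
\end{equation}

\begin{lemma}\label{lem-N}
The group $\cM$ contains $\cN$.
\end{lemma}

\begin{proof}
The group $\cN$ is generated by the meridians of the diagonals $z_r=z_{r'}$, with $r,r'$ in different pieces. Different pieces involve different sets of blocks. Hence there is a block $V_j$ involved in exactly one of $r,r'$. Let $R_2\subset R$ be the set of lines involving $V_j$, and let $R_1:=R\setminus R_2$. It is enough to prove that $\cM$ contains the kernel $\cN_j$ of
\[
\Pi\to\pi_1(\Conf_{R_1}\Sigma)\times\pi_1(\Conf_{R_2}\Sigma).
\]

Give generic values to all parameters but $\tau_j$. The lines of $R_1$ give a fixed configuration $w_0\in\Conf_{R_1}\Sigma$. Each $z_r$, $r\in R_2$, is a M\"obius function of $\tau_j$, and together they define a map $\zeta:C\to\Conf_{R_2}\Sigma$ on a maximal cofinite set $C\subset\CC$. Let
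\[
Y:=\{(w,\tau)\in\Conf_{R_1}\Sigma\times C\mid w\cap\zeta(\tau)=\emptyset\}.
\]
It maps to $\Conf_R\Sigma$, and $Y\to C$ is the pull-back of the Fadell--Neuwirth fibration $\Conf_R\Sigma\to\Conf_{R_2}\Sigma$. So each element of $\cN_j$ is represented by a loop in a fibre of $Y\to C$, and this loop is null-homotopic in $\Conf_{R_1}\Sigma$.

The other projection $Y\to\Conf_{R_1}\Sigma$ is smooth and surjective, with connected fibres $C_w\subset C$. By Nori's lemma, our loop is homotopic in $Y$ to a loop in a general $C_w$. This projection is locally trivial over the Zariski open set of those $w$ for which $C\setminus C_w$ has $|R_1||R_2|$ points. Now $w_0$ belongs to this set. Indeed, for $r\in R_2$ and $r'\in R_1$ the polynomial $Q_{rr'}$ has degree one in $\tau_j$, and by Lemma~\ref{lem-coll} its root is not a root of any other collision polynomial. Hence the loop can be taken in $C_{w_0}$, which is contained in $E^\circ$.
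\end{proof}

Let $\bar\cM$ be the image of $\cM$ in $\prod_e\Pi_e$. Let $L_e$ be the intersection of $\bar\cM$ with the factor $\Pi_e$.

\begin{lemma}\label{lem-L}
\leavevmode
\begin{enumerate}[\rm(1)]
\item If $e$ is a pencil, then $L_e$ is normal in $\Pi_e$. It contains $T_e$ and the meridians of $z_r=1$, $r\in e$.
\item If $e$ is a triangle, then $L_e$ contains $T'T_e^{-1}$ for each conjugate $T'$ of $T_e$ in $\Pi_e$.
\item The arrangement $\cA$ is saturated.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E^1\supset E^\circ$ be the open set where each piece $e$, taken separately, gives a point of $\Conf_e\Sigma$. Then $\bar\cM$ is the image of $\pi_1(E^1)$.

(1) Write $e=\Lambda_j=\{\ell(p_i,q_i)\mid i=1,2,3\}$. The $q_i$ are the images of the $p_i$ under an affine map. So the vectors $(p_i)$ and $(q_i)$ range independently over one plane $\sum n_ip_i=0$, where all $n_i\neq0$. Given $(z_i)\in\Conf_e\Sigma$, the solutions of $\sum n_ip_i=\sum n_iz_ip_i=0$ are given by
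\[
(n_1p_1,n_2p_2,n_3p_3)\in\CC\cdot(z_2-z_3,\,z_3-z_1,\,z_1-z_2).
\]
Thus $E^1$ is a dense Zariski open subset of $\Conf_e\Sigma\times\CC^*\times\CC^2$. It follows that $\bar\cM$ surjects onto $\Pi_e$, so $L_e$ is normal.

No other piece involves both $V_j$ and $V_{j+1}$. Hence the other pieces do not degenerate at a general point of the hyperplane $p_i=q_i$, nor at a general point of the subspace where $p_i=q_i$ for all $i$. Small loops near such points therefore give elements of $L_e$. In the first case we obtain a meridian of $z_i=1$. In the second case, the loop $q_i=p_i+\varepsilon e^{\sqrt{-1}\theta}$ rotates the three points $z_i$ once around $z_X=1$. This is a Dehn twist about a curve separating $e\cup\{X\}$ from $\{a,b\}$, so it is conjugate to $T_e^{\pm1}$.

(2) By (1), the element with components $T_e$ at the triangles and $1$ at the pencils belongs to $\bar\cM$. The configuration of $\Delta_j$ depends only on the value of $y_j$ at $t=0$, which ranges over
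\[
C_j:=\PP^1\setminus\{0,\infty,\pm1,\eta_j,1/\eta_j\}.
\]
The map $\pi_1(E^1)\to\prod_j\pi_1(C_j)$ is onto, since $E^1$ is Zariski open in $\prod_j(C_j\times\CC^*)$. Taking commutators, we get the assertion for $e=\Delta_j$ and all conjugates $T'$ of $T_e$ under $\pi_1(C_j)$.

We claim that these are all the conjugates of $T_e$. In Lemma~\ref{lem-normal}(2), regard $\eta_j$ as a variable $\eta$. This gives a map to $\Conf_e\Sigma$ from the surface
\[
Y:=\{(y,\eta)\mid y\neq0,\infty,\pm1;\ \eta\neq0,\infty,-1,y,1/y\}.
\]
For fixed $y$, one of the points $a,b$ moves freely. By~\eqref{eq-conj}, $\pi_1(Y)$ is transitive on the conjugates of $T_e$. The claim follows from Lemma~\ref{lem-family}, applied to the projection to $\eta$ over $\eta\neq0,\pm1,\infty$ and to the puncture $y=\eta$.

(3) By (1) and (2), $\bar\cM$ contains all conjugates of $(T_e)_e$. By Lemma~\ref{lem-N}, $\cM$ contains all conjugates of $T$. Hence $J\subset\cM$, and~\eqref{eq-M} applies.
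\end{proof}

We can now replace $\Omega$ by a much smaller object.

\begin{notation}
Let $H_j:=\pi_1(\PP^1\setminus\{0,\infty,\pm1\},\eta_j)$ and $\Sigma':=\PP^1\setminus\{0,\infty,-1\}$. We use the same letters for the following maps on $\PP^1\setminus\{0,\infty,\pm1\}$ and for the homomorphisms that they induce:
\begin{itemize}
\item the inclusion $\varphi$ into $\Sigma$ and the inclusion $\chi$ into $\Sigma'$;
\item the double coverings $\sigma(y):=y^2$ and $\iota(y):=1-y^2$ of $\Sigma$;
\item the open embedding $\psi(y):=(1-y)/2$ into $\Sigma$.
\end{itemize}
Let $\Theta$ be the set of all sextuples
\begin{equation}\label{eq-theta}
\begin{split}
\bigl(&\chi(h_1),\ \chi(h_2),\ \chi(h_3),\\
&\varphi(h_2)\iota(h_1)^{-1},\ \sigma(h_3)\sigma(h_2)^{-1},\ \psi(h_1)\varphi(h_3)^{-1}\bigr)
\end{split}
\end{equation}
with $h_j\in H_j$. The base points match by~\eqref{eq-eta}. Thus $\Theta$ is a subset of a product of six free groups of rank two.
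\end{notation}

\begin{proposition}\label{prop-red}
In each of the profinite and pro-$2$ topologies, $\Omega$ is closed if and only if $\Theta$ is closed.
\end{proposition}

\begin{proof}
We proceed in three steps.

\smallbreak
(O1) \emph{Passing to a product.} For a piece $e$, let $\FF_e$ be the free quotient of rank three of $\FF_R$ that keeps only the punctures $e\cup\{X\}$. Let $\Phi_j:=\pi_1(\Sigma,f_j(\infty))$. Using Lemma~\ref{lem-normal}(1), map $\FF_{\Lambda_j}$ onto $\Phi_j\times\ZZ$ by filling in $X$ and by counting turns around $\ell(\infty_j,\infty_{j+1})$. This is the quotient in which the loop around $X$ is made central. We obtain an epimorphism
\[
\FF_R\to\cX:=\prod_j\FF_{\Delta_j}\times\prod_j\Phi_j\times\ZZ^3 .
\]

Its kernel is contained in $\cM$. Indeed, the kernel of $\FF_R\to\prod_e\FF_e$ lies in $\cN$. For a pencil $e$, Lemma~\ref{lem-L}(1) shows that $\Pi_e/L_e$ is a quotient of $\pi_1(\Conf_e\CC^*)$ in which $T_e$ dies. The group $\pi_1(\Conf_e\CC^*)$ is a central extension of the pure mapping class group of the sphere with marked points $e\cup\{a,b\}$. Pushing $b$ around $X$ is trivial in the latter group. So the loop around $X$ in $\FF_e$ is central modulo $L_e$, as required.

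By~\eqref{eq-M} and the rule $\delta(hg)=h\delta(g)$, the set $\Omega$ is the full preimage of its image $\bar\Omega\subset\cX$. Hence $\Omega$ is closed if and only if $\bar\Omega$ is.

\smallbreak
(O2) \emph{Computing $\bar\Omega$.} Let $\gamma\in\FF$. Let $\gamma_j$ be its image in $\pi_1(\PP^1\setminus V_j,\infty)$, and let $n_j$ be its winding number around $\infty_j$ in the $t$-plane. Since the blocks are disjoint, the six elements $\gamma_j,n_j$ can be prescribed independently. Lemma~\ref{lem-normal} gives the components in $\cX$ of the image under $\delta$ of the braid of $\gamma$:
\begin{itemize}
\item In $\Phi_j$ it is $g_j(\gamma_{j+1})f_j(\gamma_j)^{-1}$.
\item In the $j$-th copy of $\ZZ$ it is the winding number of $z_{\ell(\infty_j,\infty_{j+1})}$, that is, $n_{j+1}-n_j$.
\item Identify $\FF_{\Delta_j}$ with the kernel of the first projection $\pr_1$ on $\Gamma_j:=\pi_1(\Conf_2\Sigma',(1/\eta_j,\eta_j))$. The component in $\FF_{\Delta_j}$ is $\beta_j(\gamma_j)\alpha_j(\gamma_j)^{-1}$, where $\alpha_j$ and $\beta_j$ are induced by $y_j\mapsto(1/y_j,y_j)$ and $y_j\mapsto(1/y_j,\eta_j)$. For $j=3$ it is the inverse of this element. We invert that coordinate, which does not affect closedness.
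\end{itemize}
Thus $\bar\Omega$ is the product of a set $\Omega_0\subset\prod_j\FF_{\Delta_j}\times\prod_j\Phi_j$ and the closed subgroup of vectors with zero sum in $\ZZ^3$.

\smallbreak
(O3) \emph{Eliminating the punctures $*_j$.} Put
\[
H_j^*:=\pi_1(\PP^1\setminus\{0,\infty,-1,1/\eta_j\},\eta_j).
\]
The images $(h_j,k_j)\in H_j\times H_j^*$ of $\gamma_j$ range over all pairs that have the same image in $\pi_1(\Sigma')$, as one sees in a free basis of meridians. The map $\alpha_j$ factors through $H_j$, and $\pr_2\alpha_j=\chi$. The map $\beta_j$ factors through an isomorphism from $H_j^*$ onto $\ker\pr_2\subset\Gamma_j$. So, given $d_j\in\FF_{\Delta_j}$ and $h_j\in H_j$, the equation
\[
\beta_j(k_j)=d_j\,\alpha_j(h_j)
\]
has a solution $k_j$ if and only if $\chi(h_j)=\pr_2(d_j)^{-1}$. Applying $\pr_1$ shows that $h_j$ and $k_j$ then have the same image in $\pi_1(\Sigma')$.

Let $\nu:\Conf_2\Sigma'\to\Sigma$ be the map $\nu(w_1,w_2):=w_2/w_1$. Applying $\nu$ to the same equation, we see that the image of $k_j$ under $y\mapsto\eta_jy$ is $\nu(d_j)\sigma(h_j)$. Let $\mu(w):=1-w$. Substituting in the components $g_j(\gamma_{j+1})f_j(\gamma_j)^{-1}$, we find that $\Omega_0$ is the preimage of $\Theta$ under the map that sends $(d_1,d_2,d_3,c_1,c_2,c_3)$ to
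\[
\bigl(\pr_2(d_1)^{-1},\ \pr_2(d_2)^{-1},\ \pr_2(d_3)^{-1},\ c_1\,\mu\nu(d_1),\ \nu(d_3)^{-1}c_2\,\nu(d_2),\ c_3\bigr).
\]
This map is continuous. It has a continuous section, because the epimorphisms $\pr_2:\FF_{\Delta_j}\to\pi_1(\Sigma')$ split. Hence $\Omega_0$ is closed if and only if $\Theta$ is.
\end{proof}

\section{Residually Finite Fundamental Groups}\label{sec-res}

So far the two arrangements have been treated alike. The difference appears in the sets $\Theta^+$ and $\Theta^-$ attached to $\eta^+$ and $\eta^-$. It comes from the fact that $\eta_3=-\eta_2$ in the first case, while $\eta_3=\eta_2$ in the second.

\begin{proposition}\label{prop-plus}
The set $\Theta^+$ is closed in the pro-$2$ topology.
\end{proposition}

\begin{proof}
Identify $H_3$ with $H_2$ by means of $y\mapsto-y$. This preserves $\sigma$, and it exchanges $\varphi$ and $\chi$ up to isomorphisms of their targets. The maps $\sigma$ and $\iota$ are isomorphisms onto subgroups of index two. So their images are closed, and they remain injective on pro-$2$ completions. We call an element of a completion \emph{discrete} if it lies in the original group.

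Let $\theta$ be a point of the closure of $\Theta^+$. By compactness, $\theta$ is given by~\eqref{eq-theta} for some elements $\hat h_1,\hat h_2,\hat h_3$ of the pro-$2$ completions. Its fifth coordinate therefore lies in $\sigma(H_3)$. Now $\Theta^+$ is an orbit of $H_1\times H_2\times H_3$, acting by left and right translations. After moving $\theta$ by this action, we may assume that its fifth coordinate is $1$. Then $\hat h_2=\hat h_3$.

The second and third coordinates of $\theta$ now show that both $\chi(\hat h_2)$ and $\varphi(\hat h_2)$ are discrete. They have the same image in $\pi_1(\CC^*)$. Hence there is $h_2\in H_2$ with $\chi(h_2)=\chi(\hat h_2)$ and $\varphi(h_2)=\varphi(\hat h_2)$. The fourth coordinate shows that $\iota(\hat h_1)$ is discrete, so $\hat h_1\in H_1$. The discrete triple $(\hat h_1,h_2,h_2)$ gives $\theta$. Therefore $\theta\in\Theta^+$.
\end{proof}

For $\eta^-$, put $\Phi:=\pi_1(\Sigma,\frac34)$ and identify $H:=H_1$ with the subgroup $\iota(H_1)$ of index two in $\Phi$. Then $\psi:H\to\Phi$ is a surjective virtual endomorphism of $\Phi$.

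\begin{lemma}\label{lem-fix}
If $h\in H$ and $\psi(h)=h$, then $h=1$.
\end{lemma}

\begin{proof}
Give $\PP^1\setminus\{0,\infty,\pm1\}$ and $\Sigma$ their hyperbolic metrics, and measure a homotopy class by the length of its shortest based loop. The covering $\iota$ preserves this length. The embedding $\psi$ is not a covering, so it strictly decreases the length of every non-trivial class, by the Schwarz--Pick Lemma.
\end{proof}

\begin{lemma}\label{lem-approx}
There is an element $w\neq1$ of $\pi_1(\Sigma',\eta_1)$ with the following property. For each normal subgroup $M$ of finite index in $\Phi$, there exists $h\in[H,H]$ such that $\chi(h)=w$ and $\psi(h)h^{-1}\in M$.
\end{lemma}

\begin{proof}
Let $k\in H$ be a meridian of $y=0$. Then $\psi(k)=1$, and $\chi(k)$ is part of a basis of $\pi_1(\Sigma')$. Choose $u\in[H,H]$ with $\chi(u)\neq1$. Then $w:=\chi([k,u])\neq1$.

Define normal subgroups of $\Phi$ by $M_0:=M$ and $M_{i+1}:=\psi(M_i\cap H)$. One has
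\[
[\Phi:M_{i+1}]=[H:(M_i\cap H)\ker\psi]\leq[H:M_i\cap H]\leq[\Phi:M_i].
\]
For some $i=n$ these are equalities, and then $\ker\psi\subset M_n$. Going backwards, we find $m_i\in M_i\cap H$, $0\leq i\leq n$, such that $m_n=k$ and $\psi(m_i)=m_{i+1}$ for $i<n$.

Let $K:=\ker\chi$, the normal closure in $H$ of a meridian of $y=1$. Its image $\psi(K)$ is the normal closure of a basis element of $\Phi$. Since $\Phi$ has rank two,
\[
\psi([K,H])=[\psi(K),\Phi]=[\Phi,\Phi].
\]
Moreover $[K,H]\subset K\cap[\Phi,\Phi]$. Starting from $u_n:=u$, we can thus choose $u_i\in[K,H]$ with $\psi(u_i)=u_{i+1}$ for $0\leq i<n$.

Put $e_i:=[m_i,u_i]\in[H,H]$. Then $e_0\in M$ and $\psi(e_n)=1$. For $i<n$ we have $\psi(e_i)=e_{i+1}$ and $e_i\in K$. Consequently $h:=e_0e_1\cdots e_n$ satisfies $\chi(h)=\chi(e_n)=w$ and $\psi(h)h^{-1}=e_0^{-1}\in M$.
\end{proof}

\begin{proposition}\label{prop-minus}
The set $\Theta^-$ is not closed in the profinite topology.
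\end{proposition}

\begin{proof}
Here $H_2=H_3$. Let $\theta:=(w,1,1,1,1,1)$, with $w$ as in Lemma~\ref{lem-approx}. Suppose that $\theta$ has the form~\eqref{eq-theta}. The fifth coordinate gives $h_2=h_3$, and the fourth and sixth give $h_1=\varphi(h_2)=\psi(h_1)$. By Lemma~\ref{lem-fix}, $h_1=1$, which contradicts $\chi(h_1)=w$. So $\theta\notin\Theta^-$.

On the other hand, $\varphi$ maps the kernel of $\chi$ in $H_2$ onto the normal closure of a basis element of $\Phi$, which contains $[\Phi,\Phi]$. So for any $h\in[H,H]$ we can take $h_1=h$, and $h_2=h_3\in\ker\chi$ with $\varphi(h_2)=h$. This shows that
\[
\bigl(\chi(h),1,1,1,1,\psi(h)h^{-1}\bigr)\in\Theta^- .
\]
By Lemma~\ref{lem-approx}, $\theta$ is in the closure of $\Theta^-$.
\end{proof}

The Main Theorem follows by putting these results together.

\begin{theorem}\label{thm-main}
The rational arrangements $\cA^+$ and $\cA^-$ have the same combinatorial type. The group $G(\cA^+)$ is residually $2$, and the group $G(\cA^-)$ is not residually finite.
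\end{theorem}

\begin{proof}
The first assertion is Proposition~\ref{prop-comb}. Both arrangements are saturated by Lemma~\ref{lem-L}. By Propositions~\ref{prop-red} and~\ref{prop-plus}, the twisting set of $\cA^+$ is closed in the pro-$2$ topology. By Propositions~\ref{prop-red} and~\ref{prop-minus}, that of $\cA^-$ is not closed in the profinite topology. Now apply Theorem~\ref{thm-crit}.
\end{proof}

\begin{corollary}
\leavevmode
\begin{enumerate}[\rm(1)]
\item The intersection lattice of a line arrangement does not determine whether its group is residually finite, residually nilpotent, or virtually residually nilpotent. This holds even among arrangements defined over $\QQ$.
\item The same is true for the fundamental group of the Milnor fibre.
\item No subgroup of finite index in $G(\cA^-)$ embeds in $G(\cA^+)$.
\end{enumerate}
\end{corollary}

\begin{proof}
All subgroups of $G(\cA^+)$ are residually $2$, hence residually nilpotent and residually finite. No subgroup of finite index in $G(\cA^-)$ is residually finite. None is residually nilpotent either, since finitely generated nilpotent groups are residually finite. Finally, the Milnor fibre is a connected finite covering of the complement in $\PP^2$.
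\end{proof}

\begin{remark}
We have not tried to minimize the number of lines. The proof does not show that $G(\cA^+)$ is linear or residually torsion-free nilpotent, so it does not decide whether these two properties are combinatorial. Nor does it decide whether residual finiteness can differ between Galois conjugate arrangements.
\end{remark}

\end{document}
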